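# Hyperbolicity versus non-hyperbolic ergodic measures inside symplectic homoclinic classes, beyond the $C^1$ topology

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $1<r<3/2$. For a $C^r$-generic symplectic diffeomorphism in any dimension, every homoclinic class is either hyperbolic or equal to the support of an ergodic measure with a zero Lyapunov exponent. The main step is a version of Palis's conjecture for these classes: a $C^r$-small perturbation makes the class hyperbolic or gives it a homoclinic tangency. The open and dense dichotomy conjectured by Díaz and Gorodetski is also obtained in this setting.

## 1. Introduction

### 1.1 Backgrounds and main results

An ergodic measure is *hyperbolic* when none of its Lyapunov exponents vanishes. Díaz and Gorodetski [DG] conjectured that, for typical systems, a lack of uniform hyperbolicity can always be detected by a measure that is not hyperbolic.

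**Conjecture 1.** *For $r\ge1$, the $C^r$ diffeomorphisms that are uniformly hyperbolic or have a non-hyperbolic ergodic measure contain an open and dense set.*

Recall that the *homoclinic class* $H(p)$ of a hyperbolic periodic point is the closure of the transverse intersections of the stable and unstable manifolds of its orbit.

**Conjecture 2.** *Each homoclinic class of a $C^1$-generic diffeomorphism is hyperbolic or carries a non-hyperbolic ergodic measure.*

Cheng, Crovisier, Gan, Wang and Yang [CCGWY] proved Conjecture 2, building on [GIKN, DG, BDG, W]. They asked whether the support of the measure can be the whole class, and obtained this in two cases. For robust examples and further developments see [BBD, DGWY]. For symplectic diffeomorphisms, the case $r=1$ of Conjecture 1 follows from Newhouse's dichotomy between Anosov dynamics and quasi-elliptic orbits [N]; see also [SX, BV].

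These dichotomies depend on the $C^1$ topology, in particular through Franks' lemma [F]. To change the derivative by $\eta$ at a point lying at distance $\rho$ from the rest of its orbit costs $\eta/\rho^{r-1}$ in the $C^r$ norm, and nothing bounds $\rho$ from below. See [BT] for some problems left open by this obstacle.

This paper overcomes the obstacle for symplectic diffeomorphisms when $r<3/2$. Let $(M,\omega)$ be a closed symplectic manifold of dimension $2d$. **Throughout, $1<r<3/2$**, and $\operatorname{Symp}^r(M)$ is the closure of the group $\operatorname{Symp}^\infty(M)$ of smooth symplectic diffeomorphisms in the space of $C^r$ diffeomorphisms. It is a separable Baire space.

**Main Theorem.** *For generic $f\in\operatorname{Symp}^r(M)$, every non-hyperbolic homoclinic class $H(p)$ carries a non-hyperbolic ergodic measure $\mu$ with $\operatorname{supp}(\mu)=H(p)$.*

The proof shows that a generic limit of periodic measures of the class has these properties. It combines two results.

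The first is a counterpart, for one class and in the $C^r$ topology, of the $C^1$ theorems of Newhouse [N] and Pujals–Sambarino [PS]. A *homoclinic tangency* of $p$ is a non-transverse intersection of the stable and unstable manifolds of its orbit.

**Theorem A.** *Let $p_g$ be a hyperbolic periodic point depending continuously on $g$ in an open set $\mathcal U\subset\operatorname{Symp}^r(M)$. Let $\mathcal T$ be the set of $g\in\mathcal U$ for which $p_g$ has a homoclinic tangency. Then $H(p_g)$ is hyperbolic for all $g$ in an open and dense subset of $\mathcal U\setminus\overline{\mathcal T}$.*

For a hyperbolic periodic point $q$, let $\mu_q$ be the invariant probability on its orbit $O(q)$. Let $L_d(q)$ be the sum of its positive exponents, and $\chi(q)$ the smallest of them.

**Theorem B.** *Suppose that $q$ has a homoclinic tangency for $f\in\operatorname{Symp}^r(M)$. Then there are $g$ arbitrarily close to $f$ and a periodic point $z$ of $g$, homoclinically related to $q_g$, such that $\mu_z$ is arbitrarily close to $\mu_{q_g}$ and*
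$$L_d(z)<L_d(q_g)-\tfrac17\chi(q_g).$$

The same method gives the symplectic version of Conjecture 1.

**Theorem C.** *There is an open and dense subset of $\operatorname{Symp}^r(M)$ each of whose elements is Anosov or has a non-hyperbolic ergodic measure.*

These results do not settle Conjecture 1 for general diffeomorphisms, since the symplectic structure is essential to the proof. They say nothing for $r\ge3/2$, and no claim is made that this bound is optimal.

### 1.2 Perturbing an orbit that returns close to itself

Franks' lemma keeps the orbit fixed. Here the orbit is allowed to move. The perturbation is generated by an almost convex function, so that close returns reinforce one another instead of cancelling. The function is attached to the *unknown* perturbed orbit, and Brouwer's theorem produces the orbit and the perturbation together.

Several ingredients are borrowed:

- the description of hyperbolicity by an operator on vector fields, from Mather [M];
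- exponential weights, from Combes and Thomas [CT], and the Birman–Schwinger principle;
- the monotonicity of symplectic matrices under positive perturbations, which goes back to Krein and is used for cocycles in [ABY];
- lowering exponents by mixing stable and unstable directions, which is the Mañé–Bochi mechanism [BV];
- the use of generic invariant measures, from [Si, ABC].

Section 3 constructs the perturbation. Theorem A is proved in Section 4, Theorem B and the Main Theorem in Section 5, and Theorem C in Section 6.

## 2. Preliminary

Fix a Riemannian metric on $M$. The stable and unstable spaces of a hyperbolic orbit are Lagrangian, hence of dimension $d$.

### 2.1 Lyapunov exponents and periodic measures

For an invariant probability $\mu$, put $L_0=0$ and
$$L_i(\mu)=\inf_{n\ge1}\frac1n\int\log\|\wedge^iDf^n\|\,d\mu .$$
Each $L_i$ is upper semicontinuous. For ergodic $\mu$, it is the sum of the $i$ largest exponents. The exponents occur in opposite pairs, so $\chi(\mu):=L_d(\mu)-L_{d-1}(\mu)$ is non-negative and vanishes exactly when $\mu$ is non-hyperbolic.

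Let $\mathcal M(p)$ be the closure of the set of measures $\mu_q$ with $q$ homoclinically related to $p$. Such points $q$ are dense in $H(p)$. Any two of them, $q$ and $q'$, lie in a common transitive basic set. Hence $\mu_q$ is a limit of periodic measures of the class whose orbits pass arbitrarily near $q'$.

### 2.2 The linearized operator

Let $(x_k)$ be an orbit contained in a hyperbolic set, indexed by $\mathbb Z$, or by $\mathbb Z/N$ if $f^N(x_0)=x_0$. On square-summable sequences $u_k\in T_{x_k}M$ define
$$(Tu)_k=u_k-Df(x_{k-1})u_{k-1}.$$
This operator is invertible. Put $G=\|T^{-1}\|$.

**Lemma 2.1.** *Consider orbits as above, indexed by $\mathbb Z$.*

1. *Orbits with $G\le G_0$ are uniformly hyperbolic, with constants depending only on $G_0$ and a bound for $\|Df\|$. In particular, the closure of their union is hyperbolic.*
2. *If $G>G_0$, there is a finite segment of the orbit with the following property. Any hyperbolic periodic orbit that follows this segment closely enough has $G>G_0$ on $\mathbb Z/N$, whenever $N$ is a multiple of its period exceeding the length of the segment.*

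*Proof.* Let $A\ge1$ bound $\|Df\|$, and put $\gamma=1/(4AG_0)$, assuming $G_0\geq 1$. Conjugating $T$ by multiplication by $e^{\gamma|k|}$ changes it by at most $1/(2G_0)$ in norm. So if $Tu$ equals $v$ at index $0$ and vanishes elsewhere, then $|u_k|\le2G_0e^{-\gamma|k|}|v|$. But $u_k=Df^kv^s$ for $k\ge0$ and $u_k=-Df^kv^u$ for $k<0$, where $v=v^s+v^u$. This proves (1).

If $G>G_0$, some finitely supported $u$ satisfies $\|Tu\|<\|u\|/G_0$. This inequality persists along nearby segments, which proves (2). ∎

### 2.3 Continuation of orbits

**Lemma 2.2.** *Let $f$ be smooth, let $\Lambda$ be a possibly empty hyperbolic set, and let $\mathcal U$ and $V$ be neighborhoods of $f$ and $\Lambda$. Every smooth $g$ close enough to $f$ in $\operatorname{Symp}^r(M)$ is joined to $f$ by a smooth path $(g_t)_{t\in[0,1]}$ in $\mathcal U\cap\operatorname{Symp}^\infty(M)$, with $g_0=f$, having the following property.*

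*If $x^t$ is an orbit of $g_t$, depending continuously on $t$ for the uniform distance, and $x^0\subset\Lambda$, then $x^1\subset V$.*

*Proof.* In Weinstein's chart [We], $f^{-1}\circ g$ corresponds to a $C^r$-small closed one-form. Multiplying this form by $t$ gives a path that stays $C^r$-close to $f$.

Fix a small $\delta>0$. By the stability of hyperbolic sets, if $h$ is $C^1$-close enough to $f$, any $h$-orbit that stays $\delta$-close to an $f$-orbit in $\Lambda$ stays $\delta/2$-close to it. By connectedness, $x^t$ stays $\delta/2$-close to $x^0$ for all $t$. ∎

### 2.4 Two local perturbations

In a fixed Darboux ball, an affine symplectic map close to the identity coincides, near the center, with a diffeomorphism in $\operatorname{Symp}^\infty(M)$ that is $C^\infty$-close to the identity and supported in the ball.

**Lemma 2.3.** *Suppose that $q$ has a homoclinic tangency for $f\in\operatorname{Symp}^r(M)$. Arbitrarily close to $f$ there is a smooth path $(g_t)_{0\le t\le t_0}$ of smooth maps with a common homoclinic orbit of the continuation of $q$. This orbit is tangent for $t=0$ and transverse for $t>0$. The maps coincide outside a small ball around one of its points.*

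*Proof.* Choose a ball that contains one point of the tangent orbit and whose closure meets neither $O(q)$ nor the rest of that orbit. Approximate $f$ by a smooth map. Compact parts of the invariant manifolds move little in the $C^1$ topology, so a small affine correction in the ball restores a tangency.

Next, fix the tangency point and compose the derivative there with an analytic path of symplectic matrices, starting at the identity and eventually making the two tangent spaces transverse. By analyticity they are transverse for all small $t>0$. ∎

Call a periodic point of period $\tau$ *quasi-elliptic* if $Df^\tau$ has a simple non-real eigenvalue of modulus one and does not have the eigenvalue $1$. Such a point persists under $C^1$ perturbations, by the symmetry $\lambda\mapsto1/\bar\lambda$ of the spectrum.

**Lemma 2.4.** *A non-hyperbolic periodic point of a smooth map can be made quasi-elliptic by a $C^\infty$-small symplectic perturbation.*

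*Proof.* It suffices to perturb the return matrix on its center space, which is symplectic. Write it there as $Se^X$, with $S$ semisimple and $X$ nilpotent and commuting with $S$.

If $X\ne0$, the Jacobson–Morozov theorem gives an $\mathfrak{sl}_2$-triple, with nilpotent elements $X$ and $Y$, in the reductive centralizer of $S$. For $t>0$, the element $X-tY$ is semisimple with imaginary spectrum. So the return matrix is approximated by semisimple matrices with spectrum on the unit circle. These are direct sums of rotations of symplectic planes, and their angles can be made generic. ∎

## 3. Creating a non-hyperbolic periodic orbit

**Proposition 3.1.** *Let $\mathcal K\subset\operatorname{Symp}^\infty(M)$ be $C^\infty$-compact. There is $C_0$ such that, for every $\varepsilon>0$, there is $G_0$ with the following property.*

*Let $(x_k)_{k\in\mathbb Z/N}$ be a hyperbolic periodic orbit of $f\in\mathcal K$ with $G>G_0$. Then there are $\varphi\in\operatorname{Symp}^\infty(M)$ and an orbit $(y_k)_{k\in\mathbb Z/N}$ of $f\circ\varphi$ such that:*

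1. *$\|\varphi-\mathrm{id}\|_{C^1}<\varepsilon$ and $\|\varphi-\mathrm{id}\|_{C^{3/2}}\le C_0$;*
2. *$d(x_k,y_k)<\varepsilon$ for all $k$;*
3. *$D(f\circ\varphi)^N(y_0)$ has the eigenvalue $1$.*

By interpolation, (1) makes $f\circ\varphi$ arbitrarily $C^r$-close to $f$ when $\varepsilon$ is small. In this section, the constants $c,C,\kappa$ depend only on $M$ and $\mathcal K$, and never on $N$. Operator norms are taken on $\ell^2$.

### 3.1 The scale of an orbit

An *arc* is a set of consecutive indices in $\mathbb Z/N$. A weight $w:\mathbb Z/N\to[0,\infty)$ is *$m$-admissible* if
$$\sum_{k\in I}w_k^3\le m^{-2}\qquad\text{for every arc $I$ with at most $m$ elements.}$$
These weights form a convex, shift-invariant set containing the constant $1/m$. They satisfy $w\le m^{-2/3}$. If $w$ is $m$-admissible, then $w/2$ is $2m$-admissible.

Regard weights as multiplication operators, and let $\gamma(m)$ be the maximum of $\|w^{1/2}T^{-1}w^{1/2}\|$ over $m$-admissible weights. Then
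$$G/m\le\gamma(m)\le Gm^{-2/3},\qquad \gamma(2m)\ge\gamma(m)/2.$$
Assume $G>2$, and **fix $m$ to be the first power of $2$ with $\gamma(m)\le2$**. Thus
$$1<\gamma(m)\le2,\qquad m\ge G/2.$$
From now on, "admissible" means $m$-admissible. Applying the upper bound to $(w+w')/2$ gives
$$\|w^{1/2}T^{-1}w'^{1/2}\|\le4\qquad\text{for all admissible }w,w'.\tag{3.1}$$

An operator of the form $(Eu)_k=E_ku_{k-1}$ is *$\eta$-small* if $\|E_k\|\le\eta v_k$ for some admissible $v$.

**Lemma 3.2.** *Let $E$ be $\eta$-small, with $\eta\le1/32$. Then $T-E$ is invertible, and the following hold for all admissible $w,w'$.*

1. *$\|w^{1/2}((T-E)^{-1}-T^{-1})w'^{1/2}\|\le32\eta$.*
2. *For every $1$-Lipschitz function $\theta:\mathbb Z/N\to\mathbb R$,*
$$\|w^{1/2}e^{-c\theta/m}(T-E)^{-1}e^{c\theta/m}w'^{1/2}\|\le8 .$$
3. *For every arc $I$ with at most $m$ elements,*
$$\|(T-E)^{-1}a\|_{\ell^3(I)}\le Cm^{4/3}\|a\|_\infty .$$

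*Proof.* We prove (1) for all $\eta\le1/8$. Write $E=\eta\,v^{1/2}Z\tilde v^{1/2}$, where $\tilde v_k=v_{k+1}$ and $\|Z\|\le1$. By (3.1),
$$\|w^{1/2}T^{-1}(ET^{-1})^jw'^{1/2}\|\le4(4\eta)^j .$$
Taking $w=w'=1/m$ shows that the Neumann series converges. Summing over $j\ge1$ gives (1).

For (2), let $A\ge1$ bound $\|Df\|$ and put $c=1/(32A)$. Conjugation turns $T-E$ into $T-E'$, where
$$\|E'_k\|\le2\eta v_k+2Ac/m\le\tfrac18\cdot\tfrac12(v_k+1/m).$$
So $E'$ is $1/8$-small. Apply (1) and (3.1).

For (3), put $u=(T-E)^{-1}a$, and assume that $u$ does not vanish on $I$. Choose
$$\theta=d(\cdot,I),\qquad w=m^{-2/3}\frac{|u|\,\mathbf 1_I}{\|u\|_{\ell^3(I)}},\qquad w'=1/m.$$
Both weights are admissible, so (2) gives
$$m^{-1/3}\|u\|_{\ell^3(I)}=\|w^{1/2}u\|_2\le8m^{1/2}\|e^{-c\theta/m}a\|_2\le Cm\|a\|_\infty.\qquad∎$$

Any two points of $M$ lie in a Darboux chart whose domain is a ball or a union of two disjoint balls. By compactness, we can fix a finite partition $M=\bigsqcup X_i$ such that each $\overline{X_i\cup X_j}$ lies in such a chart, with bounded image in $\mathbb R^{2d}$. For each pair, fix the chart and a smooth cutoff, with values in $[0,1]$ and compact support in the chart, equal to $1$ near $\overline{X_i\cup X_j}$.

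**Lemma 3.3.** *There are a pair $(i,j)$ and an admissible weight $w$, with support $S$, such that*
$$x_k\in X_i\cup X_j\ \ (k\in S),\qquad \sum_kw_k^3\le2m^{-2},\qquad \|w^{1/2}T^{-1}w^{1/2}\|\ge\kappa_0,$$
*where $\kappa_0>0$ depends only on $M$ and $\mathcal K$.*

*Proof.* Choose an admissible $w$ for which $P=w^{1/2}T^{-1}w^{1/2}$ has norm greater than $1$. Divide $\mathbb Z/N$ into arcs of length $m$, allowing one shorter arc. For two of these arcs, Lemma 3.2(2) gives
$$\|\mathbf 1_IP\mathbf 1_{I'}\|\le8e^{-c\,d(I,I')/m}.$$
If every block had norm at most $\kappa_1$, Schur's test would give
$$\|P\|\le C\sum_{n\ge0}\min(\kappa_1,8e^{-cn}),$$
which is less than $1$ for a small constant $\kappa_1$. So some block has norm greater than $\kappa_1$.

Split the rows and columns of that block according to the piece containing $x_k$. One of the boundedly many sub-blocks has norm at least a constant $\kappa_0$. Restrict $w$ to its rows and columns. ∎

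Fix this $w$ and $S$. Let $U$ and $\beta$ be the chart and cutoff of the pair $(i,j)$.

### 3.2 Coordinates and a symmetric operator

Let $I_U$ be the set of indices $k$ for which $x_k$ lies in a fixed small neighborhood of $\operatorname{supp}\beta$, relatively compact in $U$. For $k\in I_U$, let $c_k\in\mathbb R^{2d}$ be the coordinates of $x_k$, and use the chart $U$ translated by $-c_k$. At the other indices use charts from a fixed finite Darboux atlas, also centered at $x_k$.

The map $f$ becomes a sequence of local symplectic maps $f_k$ with $f_k(0)=0$ and uniformly bounded $C^2$ norms. We now use Euclidean norms. They are uniformly equivalent to the previous ones, so Lemmas 3.2 and 3.3 remain valid after changing their constants.

Write $\omega(a,b)=\langle Ja,b\rangle$, with $J$ the standard complex structure. Suppose that $T-E$ is invertible and that all the matrices $Df_{k-1}(0)+E_k$ are symplectic. Define
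$$B_E=\big((T-E)^{-1}-\tfrac12\big)J.$$

**Lemma 3.4.** *The operator $B_E$ is symmetric.*

*Proof.* Given $b$, put $\dot u=(T-E)^{-1}Jb$ and $\dot y=\dot u-Jb$. Then
$$\dot y_k=(Df_{k-1}(0)+E_k)\dot u_{k-1},\qquad \tfrac12(\dot u+\dot y)=B_Eb.\tag{3.2}$$
Define $\dot u',\dot y'$ from a second sequence $b'$ in the same way. Since the matrices are symplectic,
$$0=\sum_k\big(\omega(\dot u_k,\dot u'_k)-\omega(\dot y_k,\dot y'_k)\big)=\langle b',B_Eb\rangle-\langle b,B_Eb'\rangle .\qquad∎$$

Since $w\le m^{-2/3}$, Lemma 3.3 gives $\|w^{1/2}B_0w^{1/2}\|\ge\kappa$ for large $m$, where $\kappa>0$ is a constant. By symmetry, there are a sign $\sigma\in\{\pm1\}$ and a unit vector $b$ supported on $S$ such that
$$\sigma\langle a,B_0a\rangle\ge\kappa,\qquad a:=w^{1/2}b.\tag{3.3}$$
Put $K=4/\kappa$. We shall choose a small constant $\eta$, then a large constant $D$, and finally take $m$ large.

### 3.3 The perturbation attached to a configuration

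Let $\mathcal B$ be the compact convex set of sequences $u=(u_k)$ for which $|u|/\eta$ is admissible. For $u\in\mathcal B$ put
$$y_k=f_{k-1}(u_{k-1}),\qquad z_k=c_k+\tfrac12(u_k+y_k)\quad(k\in I_U).$$
Both $u_k$ and $y_k$ are $O(m^{-2/3})$. In particular $\beta(z_k)=1$ for $k\in S$.

For each coordinate $i=1,\dots,2d$, consider the function
$$t\longmapsto\max_{k\in S}\big(2Kw_k-D|t-z_k^i|^{1/2}\big)_+ .$$
Let $h_i$ be its convolution with a smooth probability density supported in $[-\rho,\rho]$. Here $\rho\le1$ is independent of $u$ and satisfies $D\rho^{1/2}\le K\min_Sw$. Then
$$h_i(z_k^i)\ge Kw_k\ \ (k\in S),\qquad 0\le h_i\le2Km^{-2/3},\qquad [h_i]_{1/2}\le D,\tag{3.4}$$
where $[\,\cdot\,]_{1/2}$ is the Hölder seminorm. The $k$-th function in the maximum has height $2Kw_k$ and support of length $2(2Kw_k/D)^2$. Therefore
$$\int h_i\le16K^3D^{-2}\sum_kw_k^3\le CD^{-2}m^{-2}.\tag{3.5}$$

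Let $\psi_i''=h_i$, with $\psi_i(0)=\psi_i'(0)=0$, and define
$$H_u(z)=\beta(z)\sum_{i=1}^{2d}\psi_i(z^i).$$
This smooth function depends continuously on $u$. On the image of the chart, $\psi_i$ and $\psi_i'$ are bounded by a constant times (3.5). Hence
$$|\nabla H_u|\le CD^{-2}m^{-2},\qquad D^2H_u=W+R,\qquad\|R\|\le Cm^{-2},\tag{3.6}$$
where $W=\beta\operatorname{diag}(h_i(z^i))$. The matrix $W$ is non-negative everywhere, and $W(z_k)\ge Kw_k\,\mathrm{Id}$ for $k\in S$.

For $s\in[0,1]$ define
$$\varphi_{s,u}=\big(\mathrm{id}+\tfrac12s\sigma J\nabla H_u\big)\circ\big(\mathrm{id}-\tfrac12s\sigma J\nabla H_u\big)^{-1}.$$
For large $m$ this is a smooth diffeomorphism, equal to the identity outside $\operatorname{supp}\beta$. Its derivative is the Cayley transform of a Hamiltonian matrix, so it is symplectic. Extend it to $M$ by the identity. In the chart,
$$\varphi_{s,u}(y)=y'\iff y'-y=s\sigma J\nabla H_u\big(\tfrac12(y+y')\big).\tag{3.7}$$
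By (3.4) and (3.6),
$$\|\varphi_{s,u}-\mathrm{id}\|_{C^1}\le Cm^{-2/3},\qquad\|\varphi_{s,u}-\mathrm{id}\|_{C^{3/2}}\le C(D+1).\tag{3.8}$$

### 3.4 The fixed point: end of the proof of Proposition 3.1

**The orbit equation.** Put $F_k(u)=J\nabla H_u(z_k)$ for $k\in I_U$, and $F_k(u)=0$ otherwise. By (3.7), the equation
$$u-y=s\sigma F(u)\tag{3.9}$$
says that $\varphi_{s,u}(y_k)=u_k$ for every $k$. In that case $(y_k)$ is an orbit of $f\circ\varphi_{s,u}$.

Define two operators by
$$\bar E_k=\int_0^1Df_{k-1}(tu_{k-1})\,dt-Df_{k-1}(0),\qquad E_k=Df_{k-1}(u_{k-1})-Df_{k-1}(0).$$
Both are $C\eta$-small. Choose $\eta$ so small that Lemma 3.2 applies to them and gives
$$\|w^{1/2}(B_E-B_0)w^{1/2}\|\le\kappa/4.\tag{3.10}$$
Since $u-y=(T-\bar E)u$, equation (3.9) is equivalent to $u=\Psi(s,u)$, where
$$\Psi(s,u)=s\sigma(T-\bar E)^{-1}F(u).$$
For an arc $I$ with at most $m$ elements, Lemma 3.2(3) and (3.6) give
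$$\|\Psi(s,u)\|_{\ell^3(I)}\le Cm^{4/3}D^{-2}m^{-2}=CD^{-2}m^{-2/3}.$$
Choose $D$ so that $CD^{-2}\le\eta$. Then $\Psi$ maps $[0,1]\times\mathcal B$ continuously into $\mathcal B$.

**The eigenvalue equation.** Let $W$ and $R$ now denote the block diagonal operators with blocks $W(z_k)$ and $R(z_k)$ for $k\in I_U$, and zero blocks elsewhere. Lemma 3.2, used with the constant weight $1/m$, gives
$$\|B_E\|\le Cm,\qquad\|w^{1/2}B_E\|\le Cm^{1/2}.$$
Since $\|R\|\le Cm^{-2}$, the operator
$$\tilde B=(\mathrm{Id}-s\sigma B_ER)^{-1}B_E$$
is well defined for large $m$. It is symmetric, and
$$\|w^{1/2}(\tilde B-B_E)w^{1/2}\|\le C/m\le\kappa/4.\tag{3.11}$$

Let $\lambda(s,u)$ be the largest eigenvalue of $s\sigma W^{1/2}\tilde BW^{1/2}$. This is a continuous function, and $\lambda(0,u)=0$.

To estimate $\lambda(1,u)$, take $\xi_k=W(z_k)^{-1/2}a_k$ on $S$ and $\xi_k=0$ elsewhere. Then $\|\xi\|^2\le1/K$. By (3.3), (3.10) and (3.11),
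$$\langle\xi,\sigma W^{1/2}\tilde BW^{1/2}\xi\rangle=\sigma\langle a,\tilde Ba\rangle\ge\kappa/2.$$
Thus $\lambda(1,u)\ge2$ for every $u\in\mathcal B$.

**Solving both equations.** Let $\pi:\mathbb R\to[0,1]$ be the nearest-point projection. By Brouwer's theorem, the map
$$(s,u)\longmapsto\big(\pi(s+1-\lambda(s,u)),\ \Psi(s,u)\big)$$
has a fixed point in $[0,1]\times\mathcal B$. The values of $\lambda$ at $s=0$ and $s=1$ exclude both endpoints. So at this fixed point (3.9) holds and $\lambda(s,u)=1$. Put $\varphi=\varphi_{s,u}$.

Let $\xi$ be an eigenvector for the eigenvalue $1$, and put $\zeta=s\sigma\tilde BW^{1/2}\xi$. Then $W^{1/2}\zeta=\xi$, so $\zeta\ne0$, and
$$\zeta=s\sigma B_E(W+R)\zeta .$$
Apply (3.2) with $s\sigma(W+R)\zeta$ in place of $b$. The resulting sequences have midpoint $\zeta$ and satisfy
$$\dot y_{k+1}=Df_k(u_k)\dot u_k,\qquad \dot u-\dot y=s\sigma J(W+R)\,\tfrac12(\dot u+\dot y).$$
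The second identity is the derivative of (3.7), so $\dot u_k=D\varphi(y_k)\dot y_k$. Hence $(\dot y_k)$ is a non-zero $N$-periodic orbit of $D(f\circ\varphi)$.

This proves item (3). Items (1) and (2) follow from (3.8) and $|y_k|\le Cm^{-2/3}$, because $m\ge G/2$ and $D$ does not depend on $\varepsilon$. ∎

## 4. Hyperbolicity versus homoclinic tangencies

This section proves Theorem A. Replacing $\mathcal U$ by $\mathcal U\setminus\overline{\mathcal T}$, assume that $p_g$ has no homoclinic tangency for any $g\in\mathcal U$.

**Lemma 4.1.** *Let $\mathcal K\subset\mathcal U\cap\operatorname{Symp}^\infty(M)$ be $C^\infty$-compact. Then $G$ is uniformly bounded on the homoclinic orbits of $p_f$, for $f\in\mathcal K$.*

*Proof.* Choose $\varepsilon$ so small that the perturbations of Proposition 3.1 and their $C^r$-limits belong to $\mathcal U$. Require also that, for any such perturbation $g$ of $f\in\mathcal K$, the $3\varepsilon$-neighborhood of $O(p_f)$ be a standard isolating neighborhood of $O(p_g)$. Thus a half-orbit contained in it is asymptotic to $O(p_g)$, and the only full orbit contained in it is $O(p_g)$.

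Let $G_0$ be given by the proposition. Suppose that a homoclinic point $x$ of some $f\in\mathcal K$ has $G>G_0$. The set $O(x)\cup O(p_f)$ is hyperbolic. The shadowing lemma gives hyperbolic periodic points $x^n\to x$, of periods $N_n\to\infty$, which follow $O(x)$ once and spend the remaining time near $O(p_f)$.

By Lemma 2.1(2), these orbits have $G>G_0$ on $\mathbb Z/N_n$ for large $n$. Proposition 3.1 provides maps $g_n$ with non-hyperbolic periodic points $y^n$, whose orbits are $\varepsilon$-close to those of $x^n$ at all times.

The maps $g_n$ are bounded in $C^{3/2}$. After extraction, $g_n\to g\in\mathcal U$ in the $C^r$ topology and $y^n\to y$. The $g$-orbit of $y$ stays within $\varepsilon$ of the $f$-orbit of $x$, so it is asymptotic to $O(p_g)$ in both directions. There is no tangency, so $\Gamma=O(y)\cup O(p_g)$ is hyperbolic.

Consider an accumulation point of a sequence $g_n^{k_n}(y^n)$ with $|k_n|\le N_n/2$. If $k_n$ is bounded, this point lies in $O(y)$. If $|k_n|\to\infty$, its entire orbit stays within $2\varepsilon$ of $O(p_f)$, so it lies in $O(p_g)$.

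Thus, for large $n$, the orbit of $y^n$ lies in an arbitrarily small neighborhood of $\Gamma$. Since $g_n\to g$ in the $C^1$ topology, that orbit is hyperbolic, a contradiction. ∎

*Proof of Theorem A.* Smooth maps are dense. It therefore suffices to show that each smooth $f\in\mathcal U$ has a neighborhood on which $H(p_g)$ is hyperbolic.

By Lemmas 4.1 and 2.1(1), the set $\Lambda=H(p_f)$ is hyperbolic. Choose a compact neighborhood $V$ of $\Lambda$ whose maximal invariant set is hyperbolic for every map near $f$.

Let $g$ be smooth and close to $f$, and let $(g_t)$ be the path of Lemma 2.2. Apply Lemma 4.1 to this path. The homoclinic orbits of $p_{g_t}$ are hyperbolic with constants independent of the orbit and of $t$. Their linearized operators therefore have uniformly bounded inverses on $\ell^\infty$.

By the implicit function theorem, each of these orbits has a continuation over a parameter interval of uniform length. The continuation remains near the periodic orbit at large positive and negative times, so it is again homoclinic. Consequently every homoclinic orbit of $p_g$ continues from $t=1$ to $t=0$, where it lies in $\Lambda$. By Lemma 2.2, the original orbit lies in $V$.

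Finally, let $g$ be any element of $\operatorname{Symp}^r(M)$ close to $f$. Its transverse homoclinic points persist for nearby smooth maps, so they also lie in $V$. Hence $H(p_g)\subset V$, and $H(p_g)$ is hyperbolic. ∎

## 5. Non-hyperbolic ergodic measures with full support

### 5.1 Lowering the exponents: proof of Theorem B

Take the path $(g_t)$ of Lemma 2.3. Write $q$ for the common periodic point, $\tau$ for its period, and put
$$\lambda=e^{-\tau\chi(q)/2}.$$

Near $q$, the map $F=g_t^\tau$ does not depend on $t$. Choose smooth coordinates $(u,s)\in\mathbb R^d\times\mathbb R^d$ in which the local unstable and stable manifolds are $\{s=0\}$ and $\{u=0\}$. Choose the norms and the neighborhood so that $\|(\partial_uF^u)^{-1}\|$ and $\|\partial_sF^s\|$ are less than $\lambda$.

We use Shilnikov's form of the inclination lemma [Sh]. For small $s_0,u_n$, there is a unique local orbit segment $(u_i,s_i)_{0\le i\le n}$ with these boundary data. It satisfies
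$$|u_i|\le C\lambda^{n-i},\qquad|s_i|\le C\lambda^i,$$
and the functions $u_0=\xi_n(s_0,u_n)$ and $s_n=\eta_n(s_0,u_n)$ have $C^1$ norms $O(\lambda^n)$.

An iterate $\Phi_t=g_t^k$ carries a point $(u^-,0)$ of the homoclinic orbit to a point $(0,s^+)$. Put
$$\delta(t)=|\det\partial_u\Phi_t^u(u^-,0)|.$$
This function is continuous, vanishes at $t=0$, and is positive for $t>0$. For large $n$, choose $t=t_n\to0$ such that
$$\delta:=\delta(t_n)=\lambda^{n/3}.$$

**The periodic point.** Orbits that alternate between the transition $\Phi_t$ and $n$ local iterates correspond to solutions of
$$\Phi_t\big(a_j,\eta_n(b_{j-1},a_j)\big)=\big(\xi_n(b_j,a_{j+1}),b_j\big),\qquad j\in\mathbb Z.\tag{5.1}$$
If $\xi_n$ and $\eta_n$ are replaced by zero, the constant sequence $(u^-,s^+)$ is a solution. At that solution the linearized system has an inverse of norm $O(1/\delta)$.

Compose (5.1) with this inverse and write it as a fixed point problem on the $\ell^\infty$-ball of radius $\lambda^{n/2}$ about the constant sequence. The resulting map has Lipschitz constant $O(\lambda^{n/2}/\delta)=o(1)$. It moves the center by $O(\lambda^n/\delta)=o(\lambda^{n/2})$. So there is a unique solution in the ball. It is constant, and gives a periodic point $z$ of period $n\tau+k$. The linearized system has no non-zero bounded solution, so $z$ is hyperbolic.

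Now solve (5.1) for $j\ge0$ only, replacing $\eta_n$ by zero in the first equation. The same contraction argument gives an orbit in $W^u(O(q))$. It converges to $O(z)$ as $j\to\infty$, because the dependence on neighboring indices has Lipschitz constant $O(\lambda^n/\delta)$. The linearized system again has no non-zero bounded solution, so this intersection with $W^s(O(z))$ is transverse. The system for $j\le0$ gives the opposite connection.

Thus $z$ is homoclinically related to $q$. Also $\mu_z\to\mu_q$ as $n\to\infty$.

**The unstable Jacobian.** Linearizing (5.1) for $j<0$ shows that, just before the transition, $E^u(z)$ is a graph over the $u$-space with slope $O(\lambda^n)$. We measure Jacobians on such graphs in the $u$-coordinate.

The transition has Jacobian $\delta+O(\lambda^{n/2})=\delta(1+o(1))$, and its image is a graph of slope $O(1/\delta)$. Along the local segment we have $\partial_sF^u=O(|u_i|)$ and $\partial_uF^s=O(|s_i|)$. By induction, the slope at time $i$ is $O(\lambda^i/\delta)$. The Jacobian of the $i$-th local step is therefore
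$$e^{\tau L_d(q)}\big(1+O(|u_i|+|s_i|+\lambda^n/\delta)\big).$$
These errors have bounded sum. So the unstable Jacobian over one period is at most $C\delta e^{n\tau L_d(q)}$, and
$$L_d(z)\le L_d(q)+\frac{\log\lambda}{3\tau}+o(1)=L_d(q)-\frac{\chi(q)}6+o(1).$$
Taking $g=g_{t_n}$ with $n$ large proves the theorem. ∎

### 5.2 A generic property

Fix a distance inducing the weak-$*$ topology on probability measures.

**Lemma 5.1.** *For generic $f\in\operatorname{Symp}^r(M)$ the following holds. If $H(q)$ is not hyperbolic, then for every $\varepsilon>0$ there is $z$ homoclinically related to $q$ such that*
$$d(\mu_z,\mu_q)<\varepsilon,\qquad L_d(z)<L_d(q)-\chi(q)/7.$$

*Proof.* By separability, countably many continuous families $(q_g)_{g\in\mathcal U}$ contain all hyperbolic periodic points of all maps. Fix one family, and take $\varepsilon=1/j$.

The set $\mathcal W\subset\mathcal U$ of maps admitting such a point $z$ is open. By Theorem B, its closure contains $\mathcal T$. Let $\mathcal H$ be the interior of the set on which $H(q_g)$ is hyperbolic. By Theorem A, $\mathcal W\cup\mathcal H$ is open and dense in $\mathcal U$.

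Remove the nowhere dense sets $\mathcal U\setminus(\mathcal W\cup\mathcal H)$, for all families and all $j$. ∎

### 5.3 End of the proof of the Main Theorem

Let $f$ satisfy Lemma 5.1, and let $H(p)$ be non-hyperbolic. The compact metric space $\mathcal M(p)$ consists of invariant measures carried by $H(p)$. A generic $\mu\in\mathcal M(p)$ has the following three properties.

- *It is ergodic.* Ergodic measures form a $G_\delta$ set, which contains the dense set of periodic measures.
- *Its support is $H(p)$.* For each open set meeting $H(p)$, the measures giving it positive mass form an open subset of $\mathcal M(p)$. This subset is dense by Section 2.1. Apply this to a countable basis.
- *It is a continuity point of $L_d$ and $L_{d-1}$ on $\mathcal M(p)$.* Both functions are upper semicontinuous.

Choose $q_n$ homoclinically related to $p$ with $\mu_{q_n}\to\mu$. Since $H(q_n)=H(p)$, Lemma 5.1 gives $z_n$ homoclinically related to $p$ with $\mu_{z_n}\to\mu$ and
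$$L_d(z_n)<L_d(q_n)-\chi(q_n)/7.$$
Passing to the limit at the continuity point $\mu$ gives
$$L_d(\mu)\le L_d(\mu)-\chi(\mu)/7.$$
Hence $\chi(\mu)=0$, and $\mu$ is non-hyperbolic. ∎

## 6. Proof of Theorem C

Let $\mathcal Q$ be the open set of maps with a quasi-elliptic periodic point. Each of them has a non-hyperbolic periodic measure. Let $\mathcal S$ be the complement of $\overline{\mathcal Q}$. It suffices to show that every smooth $f\in\mathcal S$ has a neighborhood on which the conclusion of the theorem holds.

By Lemma 2.4, all periodic points of smooth maps in $\mathcal S$ are hyperbolic. Lemma 2.1(2) and Proposition 3.1 then show that $G$ is bounded on the periodic orbits of $f$. By Lemma 2.1(1), the closure $\Lambda$ of these orbits is hyperbolic.

If $\Lambda=M$, then $f$ is Anosov, and so are the maps near it.

Otherwise, choose a compact neighborhood $V\ne M$ of $\Lambda$, taking $V$ empty if $\Lambda$ is empty. Let $g$ be smooth and close to $f$, and join it to $f$ inside $\mathcal S$ by Lemma 2.2. All periodic points along this path are hyperbolic. For each $N$, compactness and the implicit function theorem show that the fixed points of $g_t^N$ continue over the whole parameter interval. By Lemma 2.2, every periodic point of $g$ lies in $V$.

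Hyperbolic periodic points persist under approximation by smooth maps. So they lie in $V$ for *every* $g\in\operatorname{Symp}^r(M)$ near $f$.

Katok's theorem [K] states that, for a $C^r$ diffeomorphism with $r>1$, the support of a hyperbolic ergodic measure is contained in the closure of the hyperbolic periodic points. The open set $M\setminus V$ has positive volume, so some ergodic component of the invariant volume gives it positive mass. That component is non-hyperbolic. ∎
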